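\documentclass[a4paper,UKenglish]{lipics-v2021}

\usepackage{amsmath,amssymb,xspace}
\nolinenumbers

\newcommand{\FO}{\textnormal{FO}\xspace}
\newcommand{\MSO}{\textnormal{MSO}\xspace}
\newcommand{\WMSO}{\textnormal{WMSO}\xspace}
\newcommand{\MPL}{\textnormal{MPL}\xspace}
\newcommand{\WCL}{\textnormal{WCL}\xspace}
\newcommand{\CTLs}{\textnormal{CTL$^*$}\xspace}
\newcommand{\PDL}{\textnormal{PDL}\xspace}
\newcommand{\base}{\mathrm{base}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lang}{\mathcal{L}}
\newtheorem{fact}[theorem]{Fact}

\title{Deciding the First-Order Fragment of MSO over Infinite Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can one decide whether a regular tree language is definable in first-order logic (\FO) with the ancestor relation? The question goes back to Thomas (1984). For infinite trees, it has recently been singled out as out of reach even when the input is a formula of monadic path logic (\MPL) or of \CTLs.

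We prove that the problem is decidable over infinite binary trees, for \emph{all} regular languages. The proof goes through \emph{narrow} automata: B\"uchi automata in which every transition sends an accepting state to at least one child. First, we show how to decide whether a regular language and its complement are both recognised by narrow automata, which is necessary for \FO-definability. The key is a game with nested counters in which the winner needs an amount of memory that does not depend on the size of the counters. Second, we reduce \FO-separation of narrow automata to the computation of pointlike sets over finite words.

The second step also identifies \FO as a common fragment: a language of infinite binary trees is first-order definable if and only if it is definable both in \MPL and in weak chain logic.
\end{abstract}

\section{Introduction}

For two formalisms $F_1$ and $F_2$, the \emph{membership problem} $F_1\mapsto F_2$ asks whether a given specification of $F_1$ has an equivalent in $F_2$. Its most prominent instance is $\MSO\mapsto\FO$, from monadic second-order logic to first-order logic. Over finite words this instance was solved by Sch\"utzenberger, McNaughton and Papert~\cite{Sch65,MP71}, and the solution extends to infinite words~\cite{Per84}.

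Thomas raised the same question for trees~\cite{Tho84}. It is decidable over finite trees when \FO has only the child relation~\cite{BS09}. With the ancestor relation, the natural analogue of aperiodicity is not sufficient~\cite{Pot95}, and the known algebraic characterisations are not effective~\cite{BSW12}. Over infinite trees, membership algorithms that accept arbitrary regular input have been obtained for rather small target classes, such as the temporal logic EF~\cite{BI09} and Boolean combinations of open sets~\cite{BP12}. The algorithms of~\cite{CKLV13,SW16} for definability in weak \MSO (\WMSO) require a B\"uchi automaton as input.

Benerecetti, Della Monica, Matteo, Mogavero and Puppis have recently characterised \FO over infinite trees by automata, and record Thomas's problem as open~\cite{BDMMP26a}. In a second paper~\cite{BDMMP26b}, which is our starting point, they study common fragments of tree logics. They show that $\MPL\cap\WMSO$ is strictly larger than \FO, where \MPL is monadic path logic. They conclude that even the restricted problem $\MPL\mapsto\FO$ is not covered by Rabin's reduction to the problem of turning parity automata into weak ones. We solve the unrestricted problem, in the setting of~\cite{BDMMP26b}, and we do not assume a solution to any other problem.

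\begin{theorem}\label{thm:main}
Over infinite binary trees, $\MSO\mapsto\FO$ is decidable. When the answer is positive, an equivalent \FO sentence can be computed. This holds both without and with predicates for left and right children.
\end{theorem}

In particular, \FO-definability is decidable for \MPL, for \CTLs, for the modal $\mu$-calculus, and for parity automata with any number of priorities.

The proof uses an intermediate class of automata. A B\"uchi tree automaton is \emph{narrow} if every transition sends an accepting state to at least one child. Such an automaton can wait for something to happen, but only along one path at a time. Every \FO-definable language is recognised by a narrow automaton, and hence so is its complement. Our first step makes this necessary condition effective.

\begin{theorem}\label{thm:narrow}
It is decidable whether a regular language and its complement are both recognised by narrow automata. If they are, such automata can be computed.
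\end{theorem}

The second step solves a separation problem. Recall that two languages are \emph{separable} in a logic if some sentence of that logic holds on all trees of the first and on no tree of the second.

\begin{theorem}\label{thm:sep}
It is decidable whether two languages, given by narrow automata, are \FO-separable. Moreover, they are \FO-separable if and only if they are \MPL-separable.
\end{theorem}

Theorem~\ref{thm:sep} also shows what should replace \WMSO in the intersection $\MPL\cap\WMSO$ in order to obtain exactly \FO. It is weak chain logic (\WCL), in which sets range over finite chains.

\begin{theorem}\label{thm:common}
$\MPL\cap\WCL=\FO$. Consequently, $\MPL\mapsto\WCL$ and $\WCL\mapsto\MPL$ are decidable.
\end{theorem}

Several ingredients come from earlier work. Guidable automata, and their use to turn a definability question into a boundedness question, are due to Colcombet and L\"oding~\cite{CL08}. Letting a player choose the points at which a run is inspected goes back to Rabin~\cite{Rab70} and is central to~\cite{CKLV13,SW16}. The known obstacle on this route is the memory needed in games with counters, where one may hope to trade larger bounds for less memory~\cite{FHKS15}. Lemma~\ref{lem:memory} achieves such a trade for our games, by bounding the counters of both players and letting each counter restart from a value that depends on the higher ones. Lemma~\ref{lem:bounded} adapts Boja\'nczyk's game for limitedness~\cite{Boj15}. Theorem~\ref{thm:sep} relies on Henckell's theorem on pointlike sets~\cite{Hen88}, and its construction of infinite trees from finite pieces is in the spirit of Rabin's separation argument~\cite{Rab70}.

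\section{Preliminaries}

\subparagraph{Trees.}
As in~\cite{BDMMP26b}, trees are infinite, full binary and unordered. We present a tree as a map $t\colon\{0,1\}^*\to\Sigma$, where $\Sigma$ is a finite alphabet. The children of $x$ are $x0$ and $x1$, the ancestor relation is $\le$, and $t_x$ is the subtree at $x$. A \emph{branch} is an infinite path from the root. Two trees are isomorphic if they differ by exchanging the two children at any number of nodes. A \emph{language} is a set of trees closed under isomorphism. Some auxiliary sets of trees below will not be languages in this sense.

\subparagraph{Monadic logics.}
\MSO has a predicate for each letter, the relation $\le$, and quantifiers over nodes and over sets of nodes. In \FO there are no set quantifiers. In \MPL sets range over finite or infinite paths. In \WCL they range over finite chains, that is, finite sets of pairwise comparable nodes. We write $\equiv_k$ for agreement on all \FO sentences of quantifier rank at most $k$, both for trees and for finite words with their linear order. In each of these logics, agreement up to a fixed rank has finitely many classes, and each class is definable.

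\subparagraph{Tree automata.}
A \emph{parity automaton} $\B=(Q,\Sigma,\Delta,q_I,\Omega)$ has transitions $\Delta\subseteq Q\times\Sigma\times Q\times Q$ and priorities $\Omega\colon Q\to\{0,\dots,d\}$. A run is accepting if, on every branch, the greatest priority occurring infinitely often is even. The set of accepted trees is $\Lang(\B)$. The automaton is \emph{complete} if there is a transition from every state on every letter. A \emph{B\"uchi automaton} has priorities $1$ and $2$, and its states of priority $2$ are called \emph{accepting}. A set of trees is \emph{regular} if some parity automaton recognises it. By Rabin's theorem~\cite{Rab69}, the regular sets are effectively those definable in \MSO with predicates for left and right children, and their equality is decidable.

\subparagraph{Known results.}
Games on finite graphs with $\omega$-regular objectives are determined with finite memory, and their winner is computable~\cite{BL69}. We also use the following three facts.

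\begin{fact}[Guidable automata~\cite{CL08}]\label{fact:guide}
For every regular set one can compute a complete parity automaton $\B$ that recognises it and has the following property. For every parity automaton $\C$ with $\Lang(\C)\subseteq\Lang(\B)$ there is a function $g$ that maps each state $q$ of $\B$ and transition $\theta$ of $\C$ to a transition of $\B$ from $q$ on the letter of $\theta$, such that applying $g$ top-down to any accepting run of $\C$ yields an accepting run of $\B$.
\end{fact}

\begin{fact}[Pathfinders]\label{fact:path}
Let $\B$ be a parity automaton and $\C$ a B\"uchi automaton with $\Lang(\B)\cap\Lang(\C)=\emptyset$. There is a function $F$ that maps each pair of transitions of $\B$ and $\C$ on the same letter to a direction in $\{0,1\}$, with the following property. No infinite sequence of such pairs that starts in the initial states, and always continues from the states in the direction given by $F$, satisfies both acceptance conditions.
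\end{fact}

Indeed, in the emptiness game of the product automaton, the player who chooses directions wins. His objective is a Rabin condition, so he wins positionally~\cite{Zie98}.

\begin{fact}[Pointlike sets of words~\cite{Hen88,PZ18}]\label{fact:henckell}
Given regular languages $K_1,\dots,K_n$ of finite words, it is decidable whether for every $r$ there are words $w_i\in K_i$ with $w_1\equiv_r\dots\equiv_r w_n$.
\end{fact}

\subparagraph{Dynamic formulae.}
We use a variant of propositional dynamic logic (\PDL) that can see directions and siblings:
\[
\varphi ::= \neg\varphi \mid \varphi\vee\varphi \mid \langle K\rangle(\varphi_1,\dots,\varphi_n)\qquad(n\ge0).
\]
Here $K$ is a regular language of nonempty words over $\Sigma\times\{0,1\}\times\{0,1\}^n\times\{0,1\}^n$. Let $v(y)$ be the vector of truth values of $\varphi_1,\dots,\varphi_n$ at the node $y$. A step from $y$ to $yi$ is recorded by the letter $(t(y),i,v(y0),v(y1))$. The formula $\langle K\rangle(\varphi_1,\dots,\varphi_n)$ holds at $x$ if the record of some finite path from $x$ belongs to $K$. A set of trees is \emph{dynamic} if it consists of the trees whose root satisfies some given formula.

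The next lemma is the usual composition argument for chain logics~\cite{Tho87,Car15}. A proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:wcl}
Every \WCL-definable language, and hence every \FO-definable language, is dynamic.
\end{lemma}

\section{The automaton and the game}\label{sec:game}

\subparagraph{Narrow automata.}
A B\"uchi automaton is \emph{narrow} if in every transition $(q,a,q_0,q_1)$ at least one of $q_0,q_1$ is accepting. In a run, a child is \emph{heavy} if its state is not accepting. Each node has at most one heavy child. The \emph{heavy path} from a node starts there and follows heavy children for as long as possible. A run is accepting if and only if all its heavy paths are finite.

\begin{lemma}\label{lem:dyn2narrow}
From a dynamic formula one can compute an equivalent narrow automaton.
\end{lemma}

\begin{proof}
For each subformula $\langle K\rangle(\cdots)$ fix a complete deterministic word automaton for $K$, with all state sets disjoint. The tree automaton guesses the truth values of all subformulae at all nodes, checks the Boolean connectives, and checks that the whole formula is guessed true at the root. It also carries a set of \emph{forbidden} word states and a repetition-free list of \emph{pending} word states.

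At a node $x$, the initial state of each subformula $\langle K\rangle(\cdots)$ guessed false becomes forbidden. That of each such subformula guessed true is appended to the list, unless it is already there. Each forbidden state is advanced in both directions, and must not become final. Each pending state is advanced in one guessed direction, and is dropped if it becomes final. The lists at the children inherit their order from $x$, and keep only the first occurrence of each state. The state of a child is non-accepting exactly when the first entry of the list at $x$ is sent to that child and is not dropped. This automaton is narrow.

Suppose the formula holds. Guess all truth values correctly, and send every pending state along a shortest path to a final state. Along a heavy path the first entry stays first and its distance to a final state decreases. So the run is accepting.

Conversely, take an accepting run, and suppose that some pending state is never dropped. It traces an infinite path, along which its position in the list never increases. Once this position is constant, all earlier entries follow the same path and are never dropped. In particular the first entry does, which gives an infinite heavy path, a contradiction. So all pending states are eventually dropped. By induction on subformulae, all guesses are correct.
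\end{proof}

\subparagraph{The game.}
Until the end of Section~\ref{sec:narrow}, fix a regular language $L$ and an automaton $\B=(Q,\Sigma,\Delta,q_I,\Omega)$ for $L$ as in Fact~\ref{fact:guide}, with priorities in $\{0,\dots,d\}$.

For a tree $t$ we define a game $G(t)$ between Eve, who argues that $\B$ accepts $t$, and Adam. It is the usual acceptance game, cut into \emph{phases} that the two players own in turn. The owner of a phase proposes a single path, and the phase ends when the play leaves that path. At that moment the greatest priority seen during the phase is \emph{emitted}. All other moves are \emph{silent}.

Formally, a position is a pair $(x,\ell)$ of a node and a \emph{local state}. In Eve's phases, $\ell$ is a pair $\langle q,m\rangle\in Q\times\{0,\dots,d\}$. In Adam's phases, $\ell$ is a nonempty set $U$ of such pairs. The initial position is $(\varepsilon,\langle q_I,0\rangle)$. One move goes as follows.
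\begin{itemize}
\item At $(x,\langle q,m\rangle)$, Eve chooses a transition $(q,t(x),q_0,q_1)$ and $\delta\in\{0,1,\bot\}$. Then Adam chooses $i\in\{0,1\}$. Let $m'=\max(m,\Omega(q_i))$. If $i=\delta$, the play moves silently to $(xi,\langle q_i,m'\rangle)$. Otherwise it emits $m'$ and moves to $(xi,\{\langle q_i,0\rangle\})$.
\item At $(x,U)$, Adam chooses $\delta\in\{0,1,\bot\}$ and a function $f\colon\Delta\to\{0,1\}$. An \emph{option} consists of a pair $\langle q,m\rangle\in U$ and a transition $\theta=(q,t(x),q_0,q_1)$. Its \emph{direction} is $i=f(\theta)$, and its \emph{result} is $\langle q_i,\max(m,\Omega(q_i))\rangle$. Eve now has two kinds of move. She may pick an option with direction $i\ne\delta$ and result $\langle q',m'\rangle$; the play then emits $m'$ and moves to $(xi,\langle q',0\rangle)$. Or, if some option has direction $\delta$, she may move silently to $(x\delta,U')$, where $U'$ is the set of results of all options with direction $\delta$.
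\end{itemize}
Since $\B$ is complete, a move is always possible. The sets $U$ ensure that Adam, like Eve, commits to a single path during his phase.

A player \emph{stalls} if one of his or her phases lasts forever. Even priorities \emph{belong} to Eve, and odd ones to Adam. A \emph{$p$-streak of length $c$} is a segment of a play in which $p$ is emitted $c$ times and no greater priority is emitted.

\begin{lemma}\label{lem:streak}
Suppose that $L$ and its complement are recognised by narrow automata. Then there is a number $c$ such that, for every tree $t$:
\begin{enumerate}
\item if $t\in L$, Eve has a strategy under which she never stalls and there is no $p$-streak of length $c$ with $p$ odd;
\item if $t\notin L$, Adam has a strategy under which he never stalls and there is no $p$-streak of length $c$ with $p$ even.
\end{enumerate}
\end{lemma}

\begin{proof}
Let both narrow automata have at most $n$ states, and put $c=2n|Q|+1$. Given $t$, let $\C$ be the one that accepts $t$, and fix an accepting run of $\C$ on $t$. Call the \emph{defender} Eve if $t\in L$, and Adam otherwise. In his or her own phases, the defender chooses as $\delta$ the direction of the heavy child, or $\bot$ if there is none. Then the defender never stalls, and each of the defender's phases ends at a node where $\C$ is in an accepting state.

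Suppose that a play contains a $p$-streak of length $c$. Let $y_1<\dots<y_c$ be the nodes reached by its emissions of $p$. The position at each $y_j$ specifies one state of $\B$. Among $y_1,y_3,\dots,y_c$ there are two nodes $y<y'$ with the same state of $\B$ and the same state of $\C$. The play from $y$ to $y'$ contains at least two complete phases, hence one owned by the defender. So $\C$ visits an accepting state on $(y,y']$, and the greatest priority emitted there is $p$. It remains to complete the two strategies and to exclude such a loop.

(1) Let $\rho$ be the run of $\B$ obtained from the run of $\C$ by the function $g$ of Fact~\ref{fact:guide}. In her phases, Eve plays the transitions of $\rho$. In Adam's phases, she keeps track of the pair $\langle\rho(x),m\rangle\in U$, where $m$ is the greatest priority seen by $\rho$ during the phase. She picks the option given by this pair and the transition of $\rho$ if its direction is not $\delta$, and moves silently otherwise. Thus each phase emits the greatest priority of $\rho$ on that phase.

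Suppose $p$ is odd. Repeat infinitely often the part of $t$ that is below $y$ and not below $y'$, together with both runs. The new run of $\C$ is accepting. The new run of $\B$ is the one obtained from it by $g$, and it is rejecting on the repeated branch. This contradicts Fact~\ref{fact:guide}.

(2) Let $F$ be given by Fact~\ref{fact:path}, and let $\theta_x$ be the transition used by $\C$ at $x$. In Eve's phases, Adam answers a transition $\theta$ with $F(\theta,\theta_x)$. In his own phases, he plays $f=F(\cdot,\theta_x)$. The play up to $y'$ is then realised by a sequence of transitions of $\B$ that starts in $q_I$, follows $F$, and whose greatest priority in each phase is the emitted one. In Adam's phases, these transitions are found by going backwards from the option that Eve finally picked. If $p$ is even, repeating the segment from $y$ to $y'$ forever gives a sequence that follows $F$ and satisfies both acceptance conditions. This contradicts Fact~\ref{fact:path}.
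\end{proof}

\section{Narrow recognisability is decidable}\label{sec:narrow}

Lemma~\ref{lem:streak} suggests declaring as the winner the first player who obtains a long streak. We do so with nested counters. The difficulty is to decide whether \emph{some} size of the counters gives the right winner on all trees.

\subparagraph{Thresholds.}
Fix $c\ge1$. Define $M_d,\dots,M_0$, in this order, by $M_p=c+1+2c\sum_{j>p}M_j$. For a vector of integers $s=(s_d,\dots,s_0)$, put
\[
\base_p(s)=(-1)^pM_p+c\sum_{j>p}s_j .
\]
This value depends only on the counters above $p$. The vector $s$ is \emph{valid} if, for all $p$,
\[
1\le(-1)^ps_p\le(-1)^p\base_p(s).
\]
So Eve's counters are positive and Adam's are negative. By downward induction on $p$, whenever the counters above $p$ satisfy these inequalities, we have
\begin{equation}\label{eq:base}
c<(-1)^p\base_p(s)<2M_p .
\end{equation}
Hence there are finitely many valid vectors. To \emph{refresh} a counter is to set it to its base value. Several counters are always refreshed from the highest to the lowest. Let $s^0$ be the vector obtained by refreshing all counters.

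The \emph{threshold game} is $G(t)$ played with a valid vector, initially $s^0$. When $p$ is emitted, $s_p$ moves one unit towards $0$. If it reaches $0$, the game ends and is won by the player to whom $p$ belongs. Otherwise all counters below $p$ are refreshed, and we denote the resulting valid vector by $s\cdot p$. A player who stalls loses.

Each emission decreases $(|s_d|,\dots,|s_0|)$ lexicographically, so the number of phases is bounded. Each phase is a reachability game for its owner, so the threshold game is determined. Let $W(s)$ be the set of positions from which Eve wins with vector $s$. Let $L_c$ be the set of trees whose initial position lies in $W(s^0)$.

\begin{lemma}\label{lem:approx}
The set $L_c$ is dynamic, and a formula for it can be computed from $c$.
\end{lemma}

\begin{proof}
By lexicographic induction on $(|s_d|,\dots,|s_0|)$, we construct for every $q$ formulae that hold at $x$ when $(x,\langle q,0\rangle)\in W(s)$ and when $(x,\{\langle q,0\rangle\})\in W(s)$, respectively.

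After each choice by the owner of a phase, the opponent has at most one silent move. So a non-stalling strategy of the owner for one phase is a finite path from $x$, annotated with a transition (for Eve) or a function $f$ (for Adam) at each node. The owner wins if and only if there is such an annotated path for which every way of ending the phase is winning for the owner. Each such way emits some $p$ and moves to a child of a node on the path. It either ends the game, or leads to a position whose membership in $W(s\cdot p)$ is given by a formula already constructed.

A finite word automaton can guess the annotation, maintain the local state, and check all these conditions on the record of the path. This gives a formula $\langle K\rangle(\cdots)$ for Eve's phases, and the negation of one for Adam's.
\end{proof}

\begin{lemma}\label{lem:mono}
If $s$ and $s'$ are valid and $s\ge s'$ componentwise, then $W(s)\subseteq W(s')$.
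\end{lemma}

\begin{proof}
Eve uses in the game with $s'$ her winning strategy for $s$. Suppose that $p$ is emitted. If $p$ is even, then either $s'_p=1$ and she wins at once, or $s_p\ge s'_p>1$ and both games continue. If $p$ is odd, then $s_p\ne-1$ because her strategy is winning; so $s'_p\le s_p<-1$ and both games continue. When both continue, $s\cdot p\ge s'\cdot p$, since base values are monotone in the higher counters. Stalling is judged in the same way in both games.
\end{proof}

\subparagraph{Certificates.}
We now describe strategies by objects whose local size does not depend on $c$. The \emph{outcome} of a move of $G(t)$ consists of the direction taken, the next local state, and the emitted priority, if any. A set of outcomes is \emph{enforceable} by a player at a position if that player can play the move so that its outcome lies in the set. This depends only on the local state and on the label of the current node.

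A \emph{certificate} for a player $\Pi$ on $t$ is a directed graph with the following properties.
\begin{enumerate}
\item Each vertex carries a position of $G(t)$, and each position is carried by at most $2^{d+1}$ vertices. All vertices are reachable from an \emph{initial} vertex, which carries the initial position.
\item Each vertex comes with a set of outcomes enforceable by $\Pi$ at its position. Each of these outcomes either labels one outgoing edge, leading to a vertex that carries the resulting position, or is declared a \emph{stop}. There are no other edges. A stop must emit a priority belonging to $\Pi$.
\item On every infinite path, either the opponent of $\Pi$ stalls, or the greatest priority emitted infinitely often belongs to $\Pi$.
\end{enumerate}
For a path from the initial vertex to a stop emitting $p$, count the emissions of $p$ after the last emission of a greater priority (or from the start, if there is none), including the stop itself. The \emph{value} of the certificate is the least such count, or $\infty$ if there are no stops.

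A certificate of value at least $c$ gives $\Pi$ a strategy in $G(t)$ under which, in every play, the opponent stalls or there is a $p$-streak of length $c$ for some $p$ belonging to $\Pi$.

The next lemma is the heart of the argument, and the reason for the term $c\sum_{j>p}s_j$ in the base values.

\begin{lemma}\label{lem:memory}
The winner of the threshold game with parameter $c$ on $t$ has a certificate of value at least $c$ on $t$.
\end{lemma}

\begin{proof}
We treat Eve. The argument for Adam is the same after replacing $s$ by $-s$, exchanging the two parities, and applying Lemma~\ref{lem:mono} to the complements of the sets $W(s)$.

Fix a valid $s$. Up to the first emission, Eve plays a reachability game in her phases and a safety game in Adam's, so she has a positional winning strategy on $W(s)$. That is, each $v\in W(s)$ has an enforceable set $O(v,s)$ such that:
\begin{itemize}
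\item silent outcomes lead to $W(s)$;
\item an outcome emitting $p$ either ends the game in Eve's favour or leads to $W(s\cdot p)$;
\item Eve does not stall in any play that follows the sets $O(\cdot,s)$.
\end{itemize}

Call $s$ \emph{active} if it is valid and $s_p>\base_p(s)-c$ for all $p$. For odd $p$ this inequality follows from validity. Let $s$ be active and $v\in W(s)$. A \emph{jump at level $p$} at $v$ replaces $s$ by an active vector $s'$ such that $v\in W(s')$, the vectors agree above $p$, $s'_p>s_p$, and $s'$ is refreshed below $p$. Jumps increase the vector lexicographically, so every sequence of jumps is finite. We say that $s$ is \emph{settled at $v$} if it is active, $v\in W(s)$, and no jump is possible.

\smallskip\noindent\emph{At most $2^{d+1}$ vectors are settled at $v$.}
Suppose that $s$ and $s''$ are settled at $v$, agree above $p$, and satisfy $s_p\ge s''_p+2$. Let $s'$ agree with them above $p$, have $s'_p=s_p-1$, and be refreshed below $p$. Since $s''_p<s'_p<s_p$, the vector $s'$ is active.

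We claim that $s\ge s'$ componentwise. Let $j<p$, and suppose this holds above $j$. The inequality is strict at $p$, so $\base_j(s)\ge\base_j(s')+c$. As $s$ is active,
\[
s_j>\base_j(s)-c\ge\base_j(s')=s'_j .
\]
This proves the claim. By Lemma~\ref{lem:mono}, $v\in W(s')$. So $s''$ can jump to $s'$, a contradiction. Thus, once the counters above $p$ are fixed, the $p$-th counter of a settled vector takes at most two values. The bound follows.

\smallskip\noindent\emph{The certificate.}
Its vertices are pairs $(v,s)$ with $s$ settled at $v$. The initial vertex is obtained by jumping from $s^0$ at the initial position for as long as possible. The vertex $(v,s)$ comes with the set $O(v,s)$. Consider an outcome in this set, leading to a position $v'$.

If it emits an even $p$ and $s_p-1=\base_p(s)-c$, we declare it a stop. Otherwise the threshold game does not end with this outcome: for odd $p$ by the choice of $O(v,s)$, and for even $p$ because $s_p-1>\base_p(s)-c\ge1$ by~\eqref{eq:base}. Let $s'=s$ if the outcome is silent, and $s'=s\cdot p$ if it emits $p$. Then $s'$ is active and $v'\in W(s')$. We jump from $s'$ at $v'$ until we reach a settled vector $s''$, and draw an edge to $(v',s'')$. Finally, we discard all unreachable vertices. Properties 1 and 2 hold.

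\smallskip\noindent\emph{Infinite paths.}
On a path with finitely many emissions, the vector eventually changes only by jumps, so it is eventually constant. The path then follows the sets $O(\cdot,s)$ for a fixed $s$, and the player who stalls is Adam.

On any other infinite path, let $p$ be the greatest priority emitted infinitely often. The counters above $p$ eventually change only by jumps, so they are eventually constant. If $p$ were odd, then from that point on $s_p$ would never decrease and would increase infinitely often, which is impossible. So property 3 holds.

\smallskip\noindent\emph{The value.}
Consider a path to a stop emitting $p$, and the last moment at which $s_p$ was refreshed. Since that moment, no greater priority has been emitted and the counters above $p$ have not changed. Moreover, $s_p$ has decreased only through emissions of $p$, by one unit each. It started from $\base_p(s)$, and the stop would bring it to $\base_p(s)-c$. So $p$ has been emitted at least $c$ times, including the stop.
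\end{proof}

Since certificates have bounded local size, their values can be analysed by a finite game, following~\cite{Boj15}.

\begin{lemma}\label{lem:bounded}
Given a regular set $T$ and a player $\Pi$, it is decidable whether there is a finite bound on the values of all certificates for $\Pi$ on trees from $T$.
\end{lemma}

\begin{proof}
We first express the value as a distance. For each priority $p$ belonging to $\Pi$, take a copy of the certificate without the edges that emit a priority greater than $p$. Give weight $1$ to the edges that emit $p$, and weight $0$ to the others. Add two vertices \textsf{in} and \textsf{out} at every node of the tree. In the $p$-th copy, turn each stop emitting $p$ into an edge of weight $1$ to the vertex \textsf{out} of the appropriate child. Call a vertex of the $p$-th copy a \emph{start} if, in the certificate, it is initial or is the target of an edge emitting a priority greater than $p$. Give the vertex \textsf{in} of each node a copy of every edge leaving a start at that node. As all vertices of the certificate are reachable, its value is the least weight of a path from some \textsf{in} to some \textsf{out}.

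The number of vertices at each node is bounded, so we can name them by a fixed finite set of \emph{slots}. The weighted graph is then a tree $\kappa$ over a finite alphabet, whose labels list the weighted edges from the slots of a node to the slots of its children. No edge enters the slot \textsf{in}. Write $\dist(\kappa)$ for the least weight of a path from \textsf{in} to \textsf{out}. Properties 1--3 and the construction above are expressible in \MSO with left and right children. So we can compute a complete parity automaton $\mathcal D$ for the set of all $\kappa$ that arise from trees in $T$. We must decide whether $\dist$ is bounded on $\Lang(\mathcal D)$.

Consider the following game, starting in the initial state of $\mathcal D$. In each round, Builder chooses a transition from the current state. Refuter chooses a direction, and \emph{keeps} some of the edges that the letter of the transition lists for this direction. Refuter wins if both of the following hold:
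\begin{itemize}
\item[(a)] no infinite path of kept edges has infinite weight;
\item[(b)] the sequence of states violates the parity condition, or some path of kept edges leads from \textsf{in} to \textsf{out}.
\end{itemize}
This is a finite game with an $\omega$-regular objective. It suffices to show that Refuter wins if and only if $\dist$ is bounded on $\Lang(\mathcal D)$.

Suppose that Refuter wins, and fix a finite-memory winning strategy. Let $N$ be the product of the numbers of states, memory states and slots. Let Builder play an accepting run on some $\kappa$. By (b), there is a kept path from \textsf{in} to \textsf{out}. If its weight exceeded $N$, two of its edges of weight $1$ would start with the same state, memory state and slot. By repeating the moves between them forever, Builder would violate (a). Hence $\dist(\kappa)\le N$.

Conversely, suppose that $\dist\le N$ on $\Lang(\mathcal D)$. Then Refuter can choose directions so that either the parity condition is violated, or the chosen branch contains a path from \textsf{in} to \textsf{out} of weight at most $N$. Otherwise, by determinacy, Builder would have a strategy preventing this, and that strategy would describe an accepted tree with $\dist>N$.

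While choosing directions in this way, Refuter computes, for each vertex $u$ on the branch, the least weight $D(u)$ of a path from some \textsf{in} to $u$. He keeps an edge from $u$ to $u'$ of weight $w$ exactly when $D(u)+w=D(u')\le N$. He can do so online, because $D(u')$ depends only on edges already revealed. Along a kept path, $D$ increases by the weight of the path, so (a) holds. If $D(u)\le N$, then all edges of a lightest path to $u$ are kept, so (b) holds.
\end{proof}

We can now prove Theorem~\ref{thm:narrow}, in a more precise form.

\begin{proposition}\label{prop:equiv}
The following are equivalent:
(i)~$L$ and its complement are recognised by narrow automata;
(ii)~there is a finite bound on the values of Eve's certificates on trees outside $L$ and of Adam's certificates on trees in $L$;
(iii)~$L=L_c$ for some $c$;
(iv)~$L$ is dynamic.
\end{proposition}

\begin{proof}
Assume (i), and take $c$ from Lemma~\ref{lem:streak}. Suppose that Eve has a certificate of value at least $c$ on some $t\notin L$. Play her strategy against Adam's strategy from that lemma. Then Adam stalls or there is an even streak of length $c$, and both are excluded. The case of Adam and $t\in L$ is symmetric. So (ii) holds.

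Assume (ii), and let $c$ exceed the bound. By Lemma~\ref{lem:memory}, Eve wins the threshold game on no tree outside $L$, and Adam wins it on no tree in $L$. So $L=L_c$.

Lemma~\ref{lem:approx} shows that (iii) implies (iv). Lemma~\ref{lem:dyn2narrow}, applied to a formula and to its negation, shows that (iv) implies (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:narrow}]
Condition (ii) is decidable by two applications of Lemma~\ref{lem:bounded}. If it holds, we test $L=L_c$ for $c=1,2,\dots$ until we succeed. Lemmas~\ref{lem:approx} and~\ref{lem:dyn2narrow} make these tests effective and provide the two automata.
\end{proof}

\section{The common fragment of MPL and WCL is FO}\label{sec:sep}

We turn to Theorem~\ref{thm:sep}. Take the disjoint union of the two given narrow automata, and add the mirror image $(q,a,q_1,q_0)$ of each transition $(q,a,q_0,q_1)$. The result is narrow. Its two initial states accept the same languages as before, since languages are closed under isomorphism. In this section, $Q$ and $\Delta$ denote its states and transitions, and $\Lang(q)$ is the language accepted from $q$.

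A nonempty set $S\subseteq Q$ is \emph{\FO-pointlike} if for every $k$ there are trees $t^q\in\Lang(q)$, for $q\in S$, that are pairwise $\equiv_k$-equivalent. We define \emph{\MPL-pointlike} sets in the same way. In either logic, $\Lang(q)$ and $\Lang(q')$ are separable if and only if $\{q,q'\}$ is not pointlike. Indeed, if no class of some rank meets both languages, then the union of the classes meeting the first one is a separator; the converse is clear.

\subparagraph{Blocks.}
Let $\G$ be a family of nonempty subsets of $Q$. A \emph{$\G$-block} is a word
\[
w=(a_1,S_1)\cdots(a_n,S_n)\,S_{n+1},\qquad n\ge1,\quad a_i\in\Sigma,\quad S_i\in\G .
\]
It describes a path of $n$ nodes, labelled $a_1,\dots,a_n$, with $n+1$ \emph{exits}. For $i<n$, exit $i$ is the child of node $i$ that is not on the path. Exits $n$ and $n+1$ are the children of node $n$.

A \emph{run on $w$ from $q$} consists of states $q=q_1,\dots,q_n$ and \emph{exit states} $e_i\in S_i$, for $1\le i\le n+1$, such that $(q_i,a_i,q_{i+1},e_i)\in\Delta$ for all $i\le n$, where $q_{n+1}=e_{n+1}$. The run is \emph{closing} if $q_2,\dots,q_n$ are not accepting, while $e_n$ and $e_{n+1}$ are accepting. In that case the heavy path from the first node ends at node $n$.

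We say that $\G$ \emph{supports} a set $S$ if, for every $q\in S$ and every $r$, there are pairwise $\equiv_r$-equivalent $\G$-blocks $w_{q'}$, for $q'\in S$, such that each $w_{q'}$ has a run from $q'$ and $w_q$ has a closing run from $q$.

The blocks that have a run, or a closing run, from a given state form a regular language. So support is decidable by Fact~\ref{fact:henckell}. It is also monotone in $\G$. Start from the family of all nonempty subsets of $Q$, and repeatedly delete the unsupported sets. This computes the greatest family $\G^*$ that supports all its members.

\begin{proposition}\label{prop:pointlike}
For a nonempty $S\subseteq Q$, the following are equivalent:
(i)~$S$ is \FO-pointlike;
(ii)~$S\in\G^*$;
(iii)~$S$ is \MPL-pointlike.
\end{proposition}

\begin{proof}
Clearly (iii) implies (i).

\smallskip\noindent\emph{From (i) to (ii).}
Let $\mathcal P$ be the family of \FO-pointlike sets. We show that $\mathcal P$ supports all its members. Since $Q$ is finite, there is $k_0$ such that every nonempty set of states with pairwise $\equiv_{k_0}$-equivalent witnesses belongs to $\mathcal P$. For a tree $u$, let $S(u)$ be the set of states that accept some tree $\equiv_{k_0}$-equivalent to $u$. If $u\in\Lang(e)$, then $e\in S(u)\in\mathcal P$.

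For a non-root node $x$ of a tree $t$, let $w(t,x)$ be the word describing the path of proper ancestors of $x$, with $x$ as its last exit, in which each exit $y$ is annotated with $S(t_y)$. The value of $S(t_y)$ is \FO-definable from $y$, by relativisation. So every \FO sentence about $w(t,x)$ translates to an \FO formula about $t$ and $x$. Hence for every $r$ there is $k$ with the following property: if $t\equiv_k t'$, then for every non-root $x$ in $t$ there is a non-root $x'$ in $t'$ with $w(t,x)\equiv_r w(t',x')$.

Now let $q\in S\in\mathcal P$ and let $r$ be given. For the corresponding $k$, take pairwise $\equiv_k$-equivalent trees $t^{q'}\in\Lang(q')$, for $q'\in S$, with accepting runs. In $t^q$ the heavy path from the root is finite. Let $x_q$ be a child of its last node. For every other $q'\in S$, choose $x_{q'}$ with $w(t^{q'},x_{q'})\equiv_r w(t^q,x_q)$. These words are $\mathcal P$-blocks, the accepting runs induce runs on them, and the run from $q$ is closing. So $\mathcal P$ supports $S$, and $\mathcal P\subseteq\G^*$.

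\smallskip\noindent\emph{From (ii) to (iii).}
Fix $r$. A \emph{tag} is a pair $(S,q)$ with $q\in S\in\G^*$. A \emph{selector} is a function $\sigma$ that chooses an element $\sigma(S)$ of each $S\in\G^*$. Since $\G^*$ supports its members, we can fix, for each selector $\sigma$ and tag $(S,q)$, a $\G^*$-block $w(\sigma,S,q)$ and a run on it from $q$, such that:
\begin{itemize}
\item $w(\sigma,S,q)\equiv_r w(\sigma,S,q')$ for all $q,q'\in S$;
\item the run is closing when $q=\sigma(S)$.
\end{itemize}

For a sequence of selectors $\sigma_0\sigma_1\cdots$, define trees $T(j,S,q)$ as follows. The top of $T(j,S,q)$ is the path described by $w(\sigma_j,S,q)$; we call it a block of \emph{level} $j$ with \emph{set} $S$. At its exit $i$, which has set $S_i$ and exit state $e_i$, we attach $T(j+1,S_i,e_i)$. The runs on the blocks fit together into a run from $q$ on $T(j,S,q)$.

We choose the selectors so that all these runs are accepting. Each selector $\sigma$ defines a partial map $h_\sigma$ on tags. If the heavy path from the first node of $w(\sigma,S,q)$ leaves the block through exit $i$, then $h_\sigma(S,q)=(S_i,e_i)$. If it ends inside the block, then $h_\sigma(S,q)$ is undefined. This is the case when $\sigma(S)=q$. So every nonempty set of tags has a strictly smaller image under some $h_\sigma$. Therefore there is a finite word of selectors whose composite map is nowhere defined. Let $\sigma_0\sigma_1\cdots$ repeat this word forever. An infinite heavy path would cross blocks of all levels from some point on, with their tags evolving by the maps $h_{\sigma_j}$. This is impossible, so $T(0,S,q)\in\Lang(q)$.

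It remains to compare $T(0,S,q)$ and $T(0,S,q')$ for $q,q'\in S$. A path is determined by a branch and at most two nodes. So it suffices to show that Duplicator wins the $r$-round Ehrenfeucht--Fra\"iss\'e game in which each move is a node or a branch. As $r$ is arbitrary, this gives \MPL-equivalent witnesses of every rank.

A node or a branch meets a sequence of blocks, starting from the top one. In each of them it determines one position of the block's word. This is the exit through which it leaves or, for a node in its last block, the node itself.

Duplicator maintains a partial bijection between the blocks of the two trees, which initially matches the two top blocks. Matched blocks have the same level and the same set, so their words are $\equiv_r$-equivalent. For each matched pair she maintains a play of the $r$-round game on these words. She answers a move of Spoiler block by block, from the top, using her winning strategy on the words. When a position is used as an exit, her answer has the same letter, and hence the same set $S_i$. She then matches the blocks attached at these two exits and continues there. This is consistent with earlier matches, because her strategies on words preserve equality of positions. Each round uses at most one move in each word game.

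Labels are preserved by this strategy. Consider a chosen node and another chosen object, and the first block that they do not leave through the same exit. If the node lies in this block, at position $i$, and the other object has position $i'$, then the node is an ancestor of that object, or lies on it, exactly when $i\le i'$. If the node leaves this block, it is neither an ancestor of the other object nor on it. The word games preserve the order of positions, so ancestry and membership in branches are preserved, and so is equality of nodes. Hence Duplicator wins.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $q$ and $q'$ be the two initial states. By Proposition~\ref{prop:pointlike}, both \FO-separability and \MPL-separability are equivalent to $\{q,q'\}\notin\G^*$, and $\G^*$ is computable.
\end{proof}

Now let $L$ be definable both in \MPL and in \WCL. By Lemmas~\ref{lem:wcl} and~\ref{lem:dyn2narrow}, $L$ and its complement are recognised by narrow automata. They are \MPL-separable, hence \FO-separable, and so $L$ is \FO-definable. The converse is trivial. This proves the equality $\MPL\cap\WCL=\FO$ of Theorem~\ref{thm:common}.

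\section{First-order definability is decidable}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be given by an \MSO sentence. Using Theorem~\ref{thm:narrow}, decide whether $L$ and its complement are both recognised by narrow automata. If they are not, then $L$ is not \FO-definable, by Lemmas~\ref{lem:wcl} and~\ref{lem:dyn2narrow}. If they are, compute such automata, and use Theorem~\ref{thm:sep} to decide whether $L$ is \FO-separable from its complement. This is the case exactly when $L$ is \FO-definable. A defining sentence is then found by enumerating \FO sentences and testing each for equivalence with $L$.

Now suppose that both logics have predicates for left and right children. Encode an ordered tree as an unordered tree over $\Sigma\times\{0,1\}$, in which each non-root node records whether it is a left or a right child, and the root records $0$. The set of encodings is \FO-definable, and sentences of either logic translate in both directions between ordered trees and their encodings. So a regular set of ordered trees is definable in \FO with the additional predicates if and only if the language of its encodings is \FO-definable.
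\end{proof}

By the equality proved in Section~\ref{sec:sep}, an \MPL sentence has an equivalent in \WCL if and only if it has one in \FO, and the same holds with \MPL and \WCL exchanged. So Theorem~\ref{thm:main} decides both membership problems, which completes the proof of Theorem~\ref{thm:common}.

The same result can be stated for temporal logics.

\begin{corollary}
Over infinite binary trees, $\CTLs\cap\PDL=\FO$, and both $\CTLs\mapsto\PDL$ and $\PDL\mapsto\CTLs$ are decidable.
\end{corollary}

\begin{proof}
On these trees \CTLs is as expressive as \MPL~\cite{HT87}, and \PDL is contained in \WCL~\cite{Car15}. Moreover, \FO is as expressive as \CTLs with counting of children and with quantification over finite paths only~\cite{BBMP23,BDMMP26a}. On binary trees, counting of children is expressible by the ordinary next-step modalities, and each quantifier over finite paths is a \PDL modality. So $\FO\subseteq\PDL\subseteq\WCL$, and Theorems~\ref{thm:main} and~\ref{thm:common} apply.
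\end{proof}

\section{Conclusions}

We have shown that first-order definability is decidable for all regular languages of infinite binary trees (Theorem~\ref{thm:main}), and that \FO is the common fragment of \MPL and \WCL (Theorem~\ref{thm:common}). The algorithm first decides whether the language depends only on nested properties of finite paths (Proposition~\ref{prop:equiv}). If it does, the rest of the problem is a greatest fixed point of a question about finite words (Proposition~\ref{prop:pointlike}).

Infinite trees are essential to this argument, since the witnesses in Proposition~\ref{prop:pointlike} are built by an unfolding that never ends. We make no claim about definability over \emph{finite} trees. Padding finite trees to infinite ones does not reduce that problem to ours, because finiteness is not itself first-order definable. We have not treated trees of unbounded branching either, and we have not determined the complexity of the problem.

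\begin{thebibliography}{99}

\bibitem{BS09} M.~Benedikt and L.~Segoufin. Regular tree languages definable in FO and in FO$_{\mathit{mod}}$. \emph{ACM Trans.\ Comput.\ Log.}, 11(1), 2009.

\bibitem{BBMP23} M.~Benerecetti, L.~Bozzelli, F.~Mogavero, and A.~Peron. Quantifying over trees in monadic second-order logic. In \emph{LICS}, 2023.

\bibitem{BDMMP26a} M.~Benerecetti, D.~Della Monica, A.~Matteo, F.~Mogavero, and G.~Puppis. Automaton-based characterisations of first order logic over infinite trees. arXiv:2604.26364, 2026.

\bibitem{BDMMP26b} M.~Benerecetti, D.~Della Monica, A.~Matteo, F.~Mogavero, and G.~Puppis. Deciding the common fragment of CTL with past and LTL. arXiv:2606.30405, 2026.

\bibitem{Boj15} M.~Boja\'nczyk. Star height via games. In \emph{LICS}, 2015. arXiv:1708.03603.

\bibitem{BI09} M.~Boja\'nczyk and T.~Idziaszek. Algebra for infinite forests with an application to the temporal logic EF. In \emph{CONCUR}, 2009.

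\bibitem{BP12} M.~Boja\'nczyk and T.~Place. Regular languages of infinite trees that are Boolean combinations of open sets. In \emph{ICALP}, 2012.

\bibitem{BSW12} M.~Boja\'nczyk, H.~Straubing, and I.~Walukiewicz. Wreath products of forest algebras, with applications to tree logics. \emph{Log.\ Methods Comput.\ Sci.}, 8(3), 2012.

\bibitem{BL69} J.~R.~B\"uchi and L.~H.~Landweber. Solving sequential conditions by finite-state strategies. \emph{Trans.\ Amer.\ Math.\ Soc.}, 138, 1969.

\bibitem{Car15} F.~Carreiro. PDL is the bisimulation-invariant fragment of weak chain logic. In \emph{LICS}, 2015.

\bibitem{CKLV13} T.~Colcombet, D.~Kuperberg, C.~L\"oding, and M.~Vanden Boom. Deciding the weak definability of B\"uchi definable tree languages. In \emph{CSL}, 2013.

\bibitem{CL08} T.~Colcombet and C.~L\"oding. The non-deterministic Mostowski hierarchy and distance-parity automata. In \emph{ICALP}, 2008.

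\bibitem{FHKS15} N.~Fijalkow, F.~Horn, D.~Kuperberg, and M.~Skrzypczak. Trading bounds for memory in games with counters. In \emph{ICALP}, 2015. arXiv:1709.03121.

\bibitem{HT87} T.~Hafer and W.~Thomas. Computation tree logic CTL$^*$ and path quantifiers in the monadic theory of the binary tree. In \emph{ICALP}, 1987.

\bibitem{Hen88} K.~Henckell. Pointlike sets: the finest aperiodic cover of a finite semigroup. \emph{J.\ Pure Appl.\ Algebra}, 55, 1988.

\bibitem{MP71} R.~McNaughton and S.~Papert. \emph{Counter-Free Automata}. MIT Press, 1971.

\bibitem{Per84} D.~Perrin. Recent results on automata and infinite words. In \emph{MFCS}, 1984.

\bibitem{PZ18} T.~Place and M.~Zeitoun. The covering problem. \emph{Log.\ Methods Comput.\ Sci.}, 14(3), 2018. arXiv:1707.03370.

\bibitem{Pot95} A.~Potthoff. First-order logic on finite trees. In \emph{TAPSOFT}, 1995.

\bibitem{Rab69} M.~O.~Rabin. Decidability of second-order theories and automata on infinite trees. \emph{Trans.\ Amer.\ Math.\ Soc.}, 141, 1969.

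\bibitem{Rab70} M.~O.~Rabin. Weakly definable relations and special automata. In \emph{Mathematical Logic and Foundations of Set Theory}. North-Holland, 1970.

\bibitem{Sch65} M.-P.~Sch\"utzenberger. On finite monoids having only trivial subgroups. \emph{Inf.\ Control}, 8(2), 1965.

\bibitem{SW16} M.~Skrzypczak and I.~Walukiewicz. Deciding the topological complexity of B\"uchi languages. In \emph{ICALP}, 2016.

\bibitem{Tho84} W.~Thomas. Logical aspects in the study of tree languages. In \emph{CAAP}, 1984.

\bibitem{Tho87} W.~Thomas. On chain logic, path logic, and first-order logic over infinite trees. In \emph{LICS}, 1987.

\bibitem{Zie98} W.~Zielonka. Infinite games on finitely coloured graphs with applications to automata on infinite trees. \emph{Theor.\ Comput.\ Sci.}, 200, 1998.

\end{thebibliography}

\appendix

\section{Further preliminaries}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:wcl}]
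By a \emph{$k$-type} we mean a class of agreement on \WCL formulae of quantifier rank at most $k$. We show, by induction on $k$, that for every $k$-type of trees there is a dynamic formula that holds exactly at the nodes whose subtree has this type. For $k=0$ there is only one type.

The $(k+1)$-type of $t$ is determined by the set of $k$-types of the expansions $(t,X)$, where $X$ is a finite chain or a single node. Given $X$, choose a path $x_0,\dots,x_n$ from the root, with $n\ge1$, such that $X$ lies within $x_0,\dots,x_{n-1}$. The tree $t$ consists of these $n$ nodes and of $n+1$ attached subtrees: one beside each step, and one at $x_n$. Form a word with $n+1$ positions. For $i<n$, position $i$ records the label of $x_i$, whether $x_i$ is in $X$, and the $k$-type of the subtree beside the step from $x_i$. Position $n$ records the $k$-type of $t_{x_n}$.

We claim that the \MSO theory of this word, up to a rank depending only on $k$, determines the $k$-type of $(t,X)$. Consider the $k$-round Ehrenfeucht--Fra\"iss\'e game for \WCL on two expansions whose words agree up to rank $2k+2$. A finite chain consists of a set of nodes on the path and a chain inside at most one attached subtree. Duplicator answers it by at most two moves in the game on the words: the set of positions, and the position of that subtree. The two subtrees matched in this way have the same $k$-type, and she makes one move in the game on them. Her answer is again a chain, because the word game preserves the fact that all positions of the set are at or before the position of the subtree. Moves that choose a node are answered in the same way.

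A path node $x_i$ is an ancestor of the nodes of the subtree at position $j$ exactly when $i\le j$, and nodes in different attached subtrees are incomparable. So all atomic formulae are preserved, which proves the claim.

Fix a $k$-type $\tau$ of expansions. By the claim, the words that give rise to $\tau$ are recognised by a finite automaton. By the induction hypothesis, the $k$-types of the attached subtrees are given by dynamic formulae, so they can be read from the record of the path. The automaton can guess the marks for $X$. Hence the existence of an expansion of type $\tau$ is expressed by a formula $\langle K\rangle(\cdots)$. Every $(k+1)$-type is a Boolean combination of such statements, and every \WCL-definable language is a finite union of types of some rank.
\end{proof}

\end{document}
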